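\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\dif{\mathrm{d}}
\def\e{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\one{\mathbf{1}}
\def\mE{\mathbb E}\def\mP{\mathbb P}\def\mR{\mathbb R}
\def\mS{\mathbb S}\def\mT{\mathbb T}\def\mZ{\mathbb Z}
\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cI{\mathcal I}
\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\sL{\mathscr L}\def\sM{\mathscr M}\def\sF{\mathscr F}
\def\geq{\geqslant}\def\leq{\leqslant}
\allowdisplaybreaks

\begin{document}

\title[Stable-like processes with measurable coefficients]{Uniqueness and non-uniqueness of stable-like processes with measurable coefficients}
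\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation
$$\dif X_t=\sigma(X_{t-})\dif L_t$$
in $\mR^d$, where $L$ is a non-degenerate symmetric $\alpha$-stable process, $\alpha\in(0,2)$, with a possibly singular L\'evy measure, and $\sigma,\sigma^{-1}$ are only bounded and measurable. For every $\alpha$ and every $L$, we show that uniqueness in law holds for all such $\sigma$ if and only if $d\leq2$. In the plane, we prove $L^2$-maximal regularity and well-posedness of the martingale problem, from every starting point, for any measurable and uniformly elliptic family of spectral measures. For $d\geq3$, we construct a coefficient taking three values for which uniqueness fails. Two values never suffice.
\end{abstract}

\maketitle

\section{Introduction}

Fix $\alpha\in(0,2)$, and let $L_t$ be a non-degenerate symmetric $\alpha$-stable process in $\mR^d$. This means that $\mE\e^{\ii\xi\cdot L_t}=\e^{-t\psi(\xi)}$, where
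\begin{equation}\label{psi}
\psi(\xi)=\int_{\mS^{d-1}}|\xi\cdot\theta|^\alpha\Sigma(\dif\theta)>0,\quad \xi\neq0.
\end{equation}
The finite measure $\Sigma$ may be singular, so both the isotropic and the cylindrical process are included. We are concerned with the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
\dif X_t=\sigma(X_{t-})\dif L_t,\quad X_0=x.
\end{equation}
We call $\sigma:\mR^d\to\mR^d\otimes\mR^d$ \emph{elliptic} if it is Borel and both $\sigma$ and $\sigma^{-1}$ are bounded.

\medskip

For Brownian noise, uniqueness in law with an elliptic coefficient is described by three theorems. Stroock and Varadhan \cite{SV} proved it for continuous $\sigma$. Krylov \cite{Kr} proved that no continuity is needed if $d\leq2$. Almost thirty years later, Nadirashvili \cite{Na} showed that uniqueness can fail if $d\geq3$; see also Safonov \cite{Sa}.

For stable noise, the first of these theorems has several counterparts. Bass and Chen \cite{BC1} treated the cylindrical process with continuous $\sigma$. Chen and Zhang \cite{CZ} treated an arbitrary non-degenerate stable process with uniformly continuous $\sigma$, and obtained uniqueness among the solutions which satisfy a Krylov estimate. Kernels of the form $\kappa(x,y)|y|^{-d-\alpha}$ were studied in \cite{BT,MP} under quantitative continuity assumptions in $x$. Regularity estimates for singular kernels with H\"older continuous or slightly oscillating coefficients are given in \cite{FR}. If $d=1$, equation \eqref{SDE} can be solved by a time change (see, e.g., \cite{Za}). We have not found in the literature a counterpart of Krylov's planar theorem, or of Nadirashvili's example, for \eqref{SDE}.

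It is not obvious that the plane should remain special. The classical proof uses an identity for the determinant of the $2\times2$ Hessian, whereas the fractional derivatives of a function in different directions span an infinite-dimensional space. Moreover, Jiang and Xu \cite{JX} recently showed that the $L^p$ maximum principle fails, in every dimension, for general kernels comparable with $|y|^{-d-\alpha}$.

\medskip

In this paper we prove both missing theorems. Together they give the following statement.

\begin{quote}
\emph{For every $\alpha\in(0,2)$ and every $L$ as above, SDE \eqref{SDE} has a unique weak solution for all elliptic $\sigma$ and all $x\in\mR^d$ if and only if $d\leq2$.}
\end{quote}

More precisely, we obtain three results.
\begin{enumerate}[(i)]
\item In the plane, the martingale problem is well posed for every measurable, uniformly elliptic family of symmetric $\alpha$-stable L\'evy measures, with measurable terms of lower order (Theorem \ref{Main1}). This covers
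\begin{equation}\label{SDE0}
\dif X_t=\sigma(X_{t-})\dif L_t+\bar\sigma(X_{t-})\dif\bar L_t+1_{\alpha>1}b(X_t)\dif t,\quad X_0=x,
\end{equation}
where $\bar L$ is an independent symmetric $\beta$-stable process, $\beta<\alpha$, and $\bar\sigma,b$ are bounded and Borel. The ellipticity constant is arbitrary, and uniqueness holds among all weak solutions.

\item In the plane, these operators have $L^p$-maximal regularity for $p=2$ and for $p$ slightly larger than $2$ (Theorems \ref{ThL2} and \ref{ThLp}). For non-convex fully nonlinear equations, this gives a whole-space nonlocal version of Nirenberg's regularity theorem \cite{Ni}.

\item If $d\geq3$, uniqueness fails for a periodic $\sigma$ whose values are three positive diagonal matrices (Theorem \ref{Main2}). The example is not affected by changing $\sigma$ on a null set. If $\sigma$ takes only two values, uniqueness holds in every dimension (Corollary \ref{CorSDE}).
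\end{enumerate}

The positive results rest on two observations. First, all non-constant Fourier coefficients of $|\sin t|^\alpha$ are non-positive. As a consequence, every planar stable-like operator satisfies a nonlocal analogue of the Cordes condition \cite{Co,Ta}. It can then be inverted by a Neumann series involving the Beurling transform, as Bojarski \cite{Bo} did for the Beltrami equation. Second, a bounded measurable function acts boundedly on \emph{positive} measures in negative Sobolev norms. This allows us to regularize the law of an arbitrary solution, even when $\alpha$ is small. To reach every starting point we use the covering argument of Krylov and Safonov \cite{KrS}, in the way it is applied to jump processes in \cite{BC2}, and an oscillation argument in the spirit of \cite{BL}.

The counterexample shares with \cite{Na,Sa} the idea that an ambiguity at infinitesimal scales can be amplified by repeated homogenization. We implement this idea on the adjoint equation, by convex integration with laminates \cite{MS,AFS} and the iterated envelopes of Kohn and Strang \cite{KS}. Convex integration was applied to SDEs with irregular drift, by a different scheme, in \cite{LR}.

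\medskip

Section 2 collects facts about martingale problems and proves the decomposition of planar symbols. Section 3 solves the resolvent equation. Section 4 proves an estimate of Krylov's type and then well-posedness. Section 5 contains the counterexample and is independent of Sections 3 and 4.

\medskip

Convention: $C$ and $c$ are positive constants which may vary from line to line. We write $\|\cdot\|_p$ for the $L^p$-norm, $H^{s,p}=(I-\Delta)^{-s/2}L^p$, $H^\infty=\bigcap_sH^{s,2}$ and $\Delta^{\alpha/2}=-(-\Delta)^{\alpha/2}$. The Fourier multiplier with symbol $q$ is $q(\mathrm D)$. Uniqueness of weak solutions always refers to the law of $X$.

\section{Preliminaries}

\subsection{Stable-like operators and martingale solutions}
For $\gamma\in(0,2)$ and a finite measure $\Sigma$ on $\mS^{d-1}$, put
$$
\cL^\gamma_\Sigma f(x):=c_\gamma\int_{\mS^{d-1}}\int_0^\infty[f(x+r\theta)+f(x-r\theta)-2f(x)]\frac{\dif r}{r^{1+\gamma}}\Sigma(\dif\theta),
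$$
where $c_\gamma$ is chosen so that $-\cL^\gamma_\Sigma$ has symbol $\int|\xi\cdot\theta|^\gamma\Sigma(\dif\theta)$. Fix $0<\beta<\alpha<2$, two Borel families $\Sigma_x,\bar\Sigma_x$ of finite measures on $\mS^{d-1}$, and a Borel vector field $b$. Define
\begin{equation}\label{Op}
\sL_z:=\cL^\alpha_{\Sigma_z}+\cL^\beta_{\bar\Sigma_z}+1_{\alpha>1}b(z)\cdot\nabla,\qquad \sL f(x):=\sL_xf(x).
\end{equation}
The principal part of $\sL$ is $Af(x):=\cL^\alpha_{\Sigma_x}f(x)$. Until the end of Section 4 we assume that, for some $K>1$ and all $x,\xi\in\mR^d$,
\begin{align}
&K^{-1}|\xi|^\alpha\leq\psi(x,\xi):=\int_{\mS^{d-1}}|\xi\cdot\theta|^\alpha\Sigma_x(\dif\theta)\leq K|\xi|^\alpha,\tag{\textbf{H}$_A$}\label{HA}\\
&\bar\Sigma_x(\mS^{d-1})+|b(x)|\leq K.\tag{\textbf{H}$_B$}\label{HB}
\end{align}
Averaging \eqref{HA} over $|\xi|=1$ gives $c\leq\Sigma_x(\mS^{d-1})\leq C$.

\begin{definition}
Let $\cG$ be a linear map from $C_c^\infty(\mR^d)$ to bounded Borel functions, with $\|\cG f\|_\infty\leq C\|f\|_{C^2_b}$. Let $X$ be the coordinate process on the Skorokhod space $D(\mR_+;\mR^d)$. We denote by $\sM(\cG)$ the set of probability measures under which
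$$
f(X_t)-\int_0^t\cG f(X_s)\dif s
$$
is a martingale for all $f\in C_c^\infty(\mR^d)$. Those with $X_0=x$ a.s.\ form the set $\sM_x(\cG)$.
\end{definition}

\begin{remark}\label{Std}
We shall use the following standard facts.
\begin{enumerate}[(a)]
\item For $\cG=\sL$, the martingale property extends to $f\in C_b^\infty$ by a cut-off.
\item Let $\mP\in\sM(\cG)$, and let $\tau$ be a stopping time of the augmented filtration $(\sF_t)$. Almost surely on $\{\tau<\infty\}$, the conditional law of $X_{\tau+\cdot}$ given $\sF_\tau$ belongs to $\sM_{X_\tau}(\cG)$. This follows from optional stopping, since countably many test functions suffice.
\item Let $a$ be Borel with $c\leq a\leq C$. By optional stopping, the time change by the inverse of $\int_0^\cdot a(X_s)\dif s$ is a bijection from $\sM_x(\cG)$ onto $\sM_x(a^{-1}\cG)$.
\item Suppose that any two elements of $\sM(\cG)$ with the same initial law have the same one-dimensional marginals. Then any two such elements coincide, and they are strong Markov \cite[Section 4.4]{EK}.
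\item Let $\Sigma$ be as in \eqref{psi}, and let $\Sigma_x$ be the image of $|\sigma(x)\theta|^\alpha\Sigma(\dif\theta)$ under $\theta\mapsto\sigma(x)\theta/|\sigma(x)\theta|$. Define $\bar\Sigma_x$ in the same way from $\bar\sigma$ and $\bar L$. For bounded Borel coefficients, $\sM(\sL)$ is exactly the set of laws of weak solutions of \eqref{SDE0} with arbitrary initial law \cite[Theorem 2.3]{Ku}. Here $\psi(x,\xi)=\psi(\sigma(x)^*\xi)$, so \eqref{HA} holds if $\sigma$ is elliptic.
\end{enumerate}
\end{remark}

Fix $\chi\in C_c^\infty(\mR^d;[0,1])$, supported in the unit ball, with $\chi(0)=1$. Put $\chi_{y,R}:=\chi((\cdot-y)/R)$. By scaling,
\begin{equation}\label{ell}
\sup_{y,z}\|\sL_z\chi_{y,R}\|_\infty\leq\ell(R):=C\big(R^{-\alpha}+R^{-\beta}+1_{\alpha>1}R^{-1}\big).
\end{equation}

\begin{lemma}\label{LeLim}
Let $\mP_n\in\sM(\cG_n)$ have a common initial law, and suppose that $\|\cG_n\chi_{y,R}\|_\infty\leq\ell(R)$ for all $n,y,R$.
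\begin{enumerate}[(i)]
\item The sequence $(\mP_n)$ is tight, and for every bounded stopping time $\tau$,
\begin{equation}\label{Exit}
\mP_n\Big(\sup_{s\leq t}|X_{\tau+s}-X_\tau|>R\Big)\leq t\ell(R).
\end{equation}
\item Suppose that $\mP_n\to\mP$ weakly, and that for all $f\in C_c^\infty$ and $T,\delta>0$ there is $g\in C_b(\mR^d)$ with
$$
\limsup_{n\to\infty}\mE_n\int_0^T|\cG_nf-g|(X_t)\dif t+\mE\int_0^T|\cG f-g|(X_t)\dif t\leq\delta.
$$
Then $\mP\in\sM(\cG)$, and $\mP$ has the same initial law.
\item If $\sL f$ is continuous for all $f\in C_c^\infty$, then $\sM_x(\sL)\neq\emptyset$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Remark \ref{Std}(b), it suffices to prove \eqref{Exit} for $\tau=0$ and $X_0=y$. Let $\zeta=\inf\{s:|X_s-y|>R\}$. Then
$$\mP_n(\zeta\leq t)\leq1-\mE_n\chi_{y,R}(X_{t\wedge\zeta})\leq t\ell(R).$$
Tightness follows from Aldous' criterion.

(ii) Take $s_1,\dots,s_k\leq s<t\leq T$ outside the countable set of fixed discontinuities of $\mP$. Let $H$ be a continuous function of $X_{s_1},\dots,X_{s_k}$ with $|H|\leq1$. We may pass to the limit in $\mE_n[H(f(X_t)-f(X_s)-\int_s^tg(X_r)\dif r)]$, and we obtain
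$$
\Big|\mE\Big[H\Big(f(X_t)-f(X_s)-\int_s^t\cG f(X_r)\dif r\Big)\Big]\Big|\leq\delta.
$$
Let $\delta\to0$. Right continuity removes the restriction on the times. The initial law is preserved because $X_0$ is continuous on the Skorokhod space.

(iii) The operator $\cG_nf(x):=n(\e^{\sL_z/n}f-f)(x)|_{z=x}$ generates a Markov process jumping at rate $n$. We have
$$\|\cG_nf\|_\infty\leq\sup_z\|\sL_zf\|_\infty,\qquad \|\cG_nf-\sL f\|_\infty\leq n^{-1}\sup_z\|\sL_z^2f\|_\infty.$$
Now use (i), and then (ii) with $g=\sL f$.
\end{proof}

\subsection{Decomposition of the symbol}
Define $p(x,\xi)$ by $\sL_x\e^{\ii\xi\cdot}=-p(x,\xi)\e^{\ii\xi\cdot}$. The following assumption replaces the Cordes condition.

\medskip\noindent
\textbf{(H$_C$)} There are real Borel functions $a,\psi_0$, countably many complex Borel functions $h_k,q_k$, and numbers $\eta_k,\bar\eta_k\geq0$, such that for all $x,\xi$,
\begin{gather*}
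p(x,\xi)=a(x)\Big(\psi_0(\xi)+\sum_kh_k(x)q_k(\xi)\Big),\\
K^{-1}\leq a\leq K,\qquad K^{-1}|\xi|^\alpha\leq\psi_0(\xi)\leq K|\xi|^\alpha,\qquad |h_k|\leq1,\\
|q_k|\leq\eta_k\psi_0+\bar\eta_k,\qquad\sum_k\eta_k\leq1-K^{-1},\qquad\sum_k\bar\eta_k\leq K.
\end{gather*}

\begin{remark}\label{Scal}
Let $0<r\leq1$ and $\mP\in\sM(\sL)$. The process $r^{-1}(X_{r^\alpha t}-x_0)$ solves the martingale problem for the operator with symbol $r^\alpha p(x_0+rx,\xi/r)$. Each of \eqref{HA}, \eqref{HB} and \textbf{(H$_C$)} passes to this operator with the same $K$.
\end{remark}

The next theorem is the reason why the plane is special.

\begin{theorem}\label{ThDec}
Let $d=2$, and write $\xi=|\xi|(\cos\phi,\sin\phi)$. Then
\begin{equation}\label{Dec}
\psi(x,\xi)=a(x)|\xi|^\alpha\Big(1+\sum_{k\in\mZ\setminus\{0\}}\eta_kh_k(x)\e^{2\ii k\phi}\Big),
\end{equation}
where $a$ and $h_k$ are Borel, $K^{-1}\leq a\leq K$ and $|h_k|\leq1$. The numbers $\eta_k\geq0$ depend only on $\alpha$ and $K$, and satisfy
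\begin{equation}\label{eta}
\sum_k\eta_k<1,\qquad\sum_k|k|^{\alpha/4}\eta_k<\infty.
\end{equation}
\end{theorem}

\begin{proof}
Since $0<\alpha/2<1$, the binomial series gives
$$
|\sin t|^\alpha=(1-\cos^2t)^{\alpha/2}=1-\sum_{n\geq1}b_n\cos^{2n}t,\qquad0<b_n\leq Cn^{-1-\alpha/2}.
$$
The function $\cos^{2n}t$ is a convex combination of the $\e^{2\ii kt}$, $|k|\leq n$, with positive weights. Hence
\begin{equation}\label{Four}
|\sin t|^\alpha=c_0-\sum_{k\neq0}c_k\e^{2\ii kt},\qquad c_k>0,\qquad\sum_{k\neq0}|k|^{\alpha/4}c_k<\infty.
\end{equation}
Here $c_0\in(0,1)$ is the mean of $|\sin t|^\alpha$. Taking $t=0$, we find that $\sum_{k\neq0}c_k=c_0$.

Write $\theta=(-\sin t,\cos t)$, so that $|\xi\cdot\theta|=|\xi||\sin(\phi-t)|$. Let $\pi_x(\dif t)$ be $\Sigma_x$ normalized to mass one, and put
$$a(x):=c_0\Sigma_x(\mS^1),\qquad s_k(x):=\int\e^{-2\ii kt}\pi_x(\dif t).$$
Then $a(x)$ is the mean of $\psi(x,\cdot)$ on the unit circle, so $K^{-1}\leq a\leq K$. By \eqref{Four},
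$$
\psi(x,\xi)=a(x)|\xi|^\alpha\Big(1-\sum_{k\neq0}\frac{c_k}{c_0}s_k(x)\e^{2\ii k\phi}\Big).
$$
Clearly $|s_k|\leq1$. Ellipticity improves this bound for $k=\pm1$. Indeed, by Jensen's inequality and \eqref{HA}, for every $\phi$,
$$
\int\sin^2(\phi-t)\pi_x(\dif t)\geq\Big(\int|\sin(\phi-t)|^\alpha\pi_x(\dif t)\Big)^{2/\alpha}\geq(c_0K^{-2})^{2/\alpha}=:\delta\in(0,1).
$$
Therefore $|s_{\pm1}(x)|=\max_\phi\int\cos2(\phi-t)\pi_x(\dif t)\leq1-\delta$. It remains to set $\eta_{\pm1}=(1-\delta)c_{\pm1}/c_0$, $\eta_k=c_k/c_0$ for $|k|\geq2$, and $h_k=-c_ks_k/(c_0\eta_k)$.
\end{proof}

\begin{corollary}\label{CorC}
Condition \textup{\textbf{(H$_C$)}} holds, after enlarging $K$, in each of the following cases:
\begin{enumerate}[(i)]
\item $d\leq2$;
\item $d$ is arbitrary, $\sL=A$, and $x\mapsto\Sigma_x$ takes at most two values.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Take $\psi_0=|\xi|^\alpha$. For $d=2$ the principal part is given by \eqref{Dec}, and for $d=1$ it equals $a(x)|\xi|^\alpha$. Now use \eqref{Four} with $\beta$ in place of $\alpha$ (if $d=2$), together with \eqref{HB}. This expresses $(p-\psi)/a$ as a series $\sum_jh'_j(x)q'_j(\xi)$ with
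$$|h'_j|\leq1,\qquad |q'_j(\xi)|\leq c'_j(|\xi|^\beta+1_{\alpha>1}|\xi|),\qquad \sum_jc'_j<\infty.$$
For every $\delta>0$ we have $|\xi|^\beta+1_{\alpha>1}|\xi|\leq\delta|\xi|^\alpha+C_\delta$. Choose $\delta$ so that $\sum\eta_k+\delta\sum c'_j<1$.

(ii) Let $\psi_1,\psi_2$ be the two symbols. Take $a=1$, $\psi_0=(\psi_1+\psi_2)/2$, $q_1=(\psi_1-\psi_2)/2$ and $h_1(x)=\pm1$. By \eqref{HA}, $|q_1|\leq\frac{K^2-1}{K^2+1}\psi_0$.
\end{proof}

\section{Maximal regularity for the nonlocal elliptic equation}

Assume \textbf{(H$_C$)}. For $u\in H^\infty$, Fourier inversion gives, at every point,
\begin{equation}\label{Ser}
\sL u=-a\Big(\psi_0(\mathrm D)u+\sum_kh_k\,q_k(\mathrm D)u\Big).
\end{equation}
This formula extends $\sL$ to a bounded operator from $H^{\alpha,2}$ to $L^2$. Let $\varrho\in C_c^\infty$ be a probability density, let $\varrho_m=m^d\varrho(m\,\cdot)$, and put
$$
\sL^mf(x):=\int_{\mR^d}\sL_zf(x)\varrho_m(x-z)\dif z.
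$$
The operator $\sL^m$ has the form \eqref{Op} and satisfies \eqref{HA} and \eqref{HB} with the same $K$. If $a\equiv1$, it also satisfies \textbf{(H$_C$)}, with $h_k^m:=h_k*\varrho_m$ in place of $h_k$.

\begin{theorem}\label{ThL2}
Assume \textup{\textbf{(H$_C$)}}, and let $\lambda\geq2K^2$.
\begin{enumerate}[(i)]
\item The operator $\lambda a-\sL$ is an isomorphism from $H^{\alpha,2}$ onto $L^2$.
\item Let $a\equiv1$ and $f\in C_c^\infty$. Then $u_m:=(\lambda-\sL^m)^{-1}f$ belongs to $H^\infty$, and converges to $(\lambda-\sL)^{-1}f$ in $H^{\alpha,2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By \eqref{Ser},
$$
\lambda a-\sL=a(I+T)(\lambda+\psi_0(\mathrm D)),\qquad T:=\sum_kh_k\,\frac{q_k}{\lambda+\psi_0}(\mathrm D).
$$
By Plancherel's theorem, $\|T\|_{L^2\to L^2}\leq\sum_k(\eta_k+\bar\eta_k/\lambda)\leq1-(2K)^{-1}$. Hence $I+T$ is invertible.

(ii) Define $T_m$ with $h_k^m$ in place of $h_k$. It satisfies the same bound, and $T_m\to T$ strongly by dominated convergence. Put $g_m=(I+T_m)^{-1}f$ and $g=(I+T)^{-1}f$. Then
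$$g_m-g=(I+T_m)^{-1}(T-T_m)g\to0\quad\mbox{in }L^2,$$
which is the asserted convergence. Next, let $T_m^y$ be defined with $h_k^m(\cdot+y)$. For fixed $m$, the derivatives of $h_k^m$ of any given order are bounded uniformly in $k$. Thus $y\mapsto T_m^y$ is smooth in operator norm, and
$$y\mapsto g_m(\cdot+y)=(I+T_m^y)^{-1}f(\cdot+y)$$
is a smooth $L^2$-valued map. So $g_m$ and $u_m$ belong to $H^\infty$.
\end{proof}

The next result is not needed later. It shows what Theorem \ref{ThDec} gives beyond $L^2$.

\begin{theorem}\label{ThLp}
Let $d=2$. There are $p_0>2$ and $C$, depending only on $\alpha$ and $K$, such that the following hold for $p\in[2,p_0]$.
\begin{enumerate}[(i)]
\item $A$ extends to a bounded operator from $H^{\alpha,p}$ to $L^p$, and $\|\Delta^{\alpha/2}u\|_p\leq C\|Au\|_p$.
\item Let $\cI u:=\inf_i\sup_jA_{ij}u$, where the $A_{ij}=\cL^\alpha_{\Sigma^{ij}}$ are countably many operators with constant coefficients satisfying \eqref{HA}. If $u\in H^{\alpha,p}$ and $\cI u=f\in H^{1,p}$, then
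$$\|\nabla\Delta^{\alpha/2}u\|_p\leq C\|\nabla f\|_p.$$
In particular, $u\in C^{\alpha+\gamma}$ for $0<\gamma<1-2/p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S_k$ be the multiplier with symbol $\e^{2\ii k\phi}$, which is a power of the Beurling transform. It is an isometry of $L^2$, and has norm at most $Ck^2$ on $L^4$ by Mikhlin's theorem. By interpolation, its norm on $L^p$ is at most $(Ck^2)^{2-4/p}$ for $p\in[2,4]$. By \eqref{eta} and dominated convergence, there are $p_0>2$ and $\vartheta<1$ such that $\sum\eta_k\|S_k\|_{L^p\to L^p}\leq\vartheta$ for $p\in[2,p_0]$. By \eqref{Dec}, $A$ therefore extends to $H^{\alpha,p}$.

For $v\in H^{\alpha,p}$, put $g=\Delta^{\alpha/2}v$ and $G=\sum\eta_k|S_kg|$. Then
$$|a^{-1}Av-g|\leq G\ \mbox{ a.e.},\qquad \|G\|_p\leq\vartheta\|g\|_p.$$
This proves (i). The same pointwise bound holds for each $A_{ij}$, with the same $G$. So, almost everywhere on $\{|g|>G\}$, all the $A_{ij}v$ have the sign of $g$ and modulus at least $K^{-1}(|g|-G)$. Hence
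$$|g|\leq G+K|\cI(u+v)-\cI u|\quad\mbox{a.e.}$$
For $v=u(\cdot+y)-u$, this gives $(1-\vartheta)\|\Delta^{\alpha/2}v\|_p\leq K|y|\|\nabla f\|_p$. The estimate in (ii) follows. Thus $u\in H^{1+\alpha,p}$, and Sobolev's embedding completes the proof.
\end{proof}

\section{Uniqueness of martingale solutions}

This section is devoted to the following theorem. All constants depend only on $d,\alpha,\beta,K$, unless stated otherwise.

\begin{theorem}\label{Main1}
Assume \eqref{HA} and \eqref{HB}. Suppose that $d\leq2$ or, more generally, that \textup{\textbf{(H$_C$)}} holds. Then, for every $x\in\mR^d$, the set $\sM_x(\sL)$ has exactly one element, and this element is strong Markov.
\end{theorem}

By Corollary \ref{CorC}, we may assume \textbf{(H$_C$)} throughout the section.

\subsection{An estimate of Krylov's type}
Let $n_0$ be the smallest integer $n\geq0$ with $(n+1)\alpha>d/2$.

\begin{theorem}\label{ThKr}
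For every $\mP\in\sM(\sL)$ and every Borel function $f$,
\begin{equation}\label{Kry}
\mE\int_0^\infty t^{n_0}\e^{-t}|f(X_t)|\dif t\leq C\|f\|_2.
\end{equation}
\end{theorem}

\begin{proof}
Let $\mu_{-1}$ be the law of $X_0$. For $n\geq0$, define a probability measure by
$$
\mu_n(f):=\mE\int_0^\infty\frac{t^n}{n!}\e^{-t}f(X_t)\dif t.
$$
The martingale property and an integration by parts in $t$ give
\begin{equation}\label{Rec}
\mu_n(f-\sL f)=\mu_{n-1}(f),\qquad f\in C_b^\infty,\ n\geq0.
\end{equation}

Fix $\delta>0$. For $s\geq0$ and a finite complex measure $\mu$, put $\hat\mu(\xi)=\int\e^{\ii\xi\cdot x}\mu(\dif x)$ and
$$
[\mu]_s^2:=\int_{\mR^d}|\hat\mu(\xi)|^2(1+|\xi|^2)^{-s}\e^{-\delta|\xi|^2}\dif\xi<\infty.
$$
The weight is a mixture of centred Gaussians. Therefore
$$[\mu]_s^2=\iint\Phi(x-y)\mu(\dif x)\bar\mu(\dif y)$$
for a bounded function $\Phi\geq0$. It follows that
\begin{equation}\label{Pos}
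[h\mu]_s\leq\sup|h|\cdot[\mu]_s\quad\mbox{if $\mu\geq0$ and $h$ is bounded and Borel.}
\end{equation}

Put $\nu=a\mu_n$. Taking $f(x)=\e^{\ii\xi\cdot x}$ in \eqref{Rec}, we get
$$
\psi_0\hat\nu=\hat\mu_{n-1}-\hat\mu_n-\sum_kq_k\widehat{h_k\nu}.
$$
Let $R^\alpha=4K^3$. For $|\xi|\geq R$, this identity yields
$$
|\hat\nu|\leq K|\xi|^{-\alpha}|\hat\mu_{n-1}|+KR^{-\alpha}|\hat\mu_n|+\sum_k(\eta_k+KR^{-\alpha}\bar\eta_k)|\widehat{h_k\nu}|.
$$
For $|\xi|<R$ we use $|\hat\nu|\leq K$. By \eqref{Pos}, $[h_k\nu]_s\leq[\nu]_s$ and $[\mu_n]_s\leq K[\nu]_s$. Minkowski's inequality now gives
$$
[\nu]_s\leq C+2K[\mu_{n-1}]_{s+\alpha}+\big(1-K^{-1}+2K^2R^{-\alpha}\big)[\nu]_s.
$$
The last coefficient equals $1-(2K)^{-1}$. Hence
$$[\mu_n]_s\leq C(1+[\mu_{n-1}]_{s+\alpha}),$$
with $C$ independent of $\delta$. By the choice of $n_0$, we also have $[\mu_{-1}]_{(n_0+1)\alpha}\leq C$. Taking $s=(n_0-n)\alpha$ for $n=0,\dots,n_0$, we arrive at $[\mu_{n_0}]_0\leq C$. Letting $\delta\to0$, we conclude that $\mu_{n_0}$ has a density whose $L^2$-norm is at most $C$.
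\end{proof}

\subsection{Hitting probabilities and a H\"older estimate}
If $n_0>0$, estimate \eqref{Kry} degenerates at $t=0$. We compensate for this by a continuity estimate. Cubes are closed, with edges parallel to the axes, and $RQ$ is the cube concentric with $Q$ and $R$ times as large. For a compact set $\Gamma$, let $\tau_\Gamma:=\inf\{t\geq0:X_t\in\Gamma\}$.

\begin{lemma}\label{LeHit}
There are $t_0>0$ and $\delta_0\in(0,1)$ with the following property. If $Q$ is a cube of side $r\leq1$ and $\Gamma\subset Q$ is compact with $|\Gamma|\geq|Q|/2$, then
$$
\mP(\tau_\Gamma\leq t_0r^\alpha)\geq\delta_0\quad\mbox{for all }x\in Q,\ \mP\in\sM_x(\sL).
$$
\end{lemma}

\begin{proof}
By Remark \ref{Scal}, we may take $Q=[-\frac12,\frac12]^d$. The proof has two steps.

\smallskip\noindent
(1) We first treat sets of almost full measure. Let $\varphi(x)=\e^{-M|x|^2}$ with $M\geq1$. Then
\begin{align*}
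\frac{\varphi(x+y)+\varphi(x-y)-2\varphi(x)}{\varphi(x)}&=2\e^{-M|y|^2}\cosh(2Mx\cdot y)-2\\
&\geq4M^2(x\cdot y)^2\e^{-M|y|^2}-2(1-\e^{-M|y|^2}).
\end{align*}
By \eqref{HA} and H\"older's inequality, $\int(x\cdot\theta)^2\Sigma_x(\dif\theta)\geq c|x|^2$. Consequently,
$$
\sL\varphi(x)\geq\big(cM^{1+\alpha/2}|x|^2-CM^{\alpha/2}-2KM|x|\big)\varphi(x).
$$
Fix $M$ so large that the bracket is at least $1$ for $|x|\geq\frac12$. Then $\varphi-\sL\varphi\leq C\varphi1_Q$. Let $x\in3Q$ and $\mP\in\sM_x(\sL)$. By \eqref{Rec}, $\mu_{n-1}(\varphi)\leq C\mu_n(\varphi1_Q)$ for each $n\geq0$. Iterating, we get $\mu_{n_0}(Q)\geq c\varphi(x)\geq c_1>0$.

By \eqref{Kry}, there is $\delta_1\in(0,\frac12)$ such that $\mu_{n_0}(\Gamma)\geq c_1/2$ whenever $|\Gamma\cap Q|\geq1-\delta_1$. On the other hand,
$$\mu_{n_0}(\Gamma)\leq\mE\int_{\tau_\Gamma}^\infty t^{n_0}\e^{-t}\dif t\leq C\,\mE\e^{-\tau_\Gamma/2}.$$
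We now rescale, and use $\e^{-\tau/2}\geq\e^{-r^{-\alpha}\tau/2}$ for $r\leq1$. This gives $c_2\in(0,1)$ such that, for every cube $Q'$ of side at most one, every starting point in $3Q'$ and every compact set $\Gamma$,
\begin{equation}\label{Hit1}
|\Gamma\cap Q'|\geq(1-\delta_1)|Q'|\quad\Longrightarrow\quad\mE\e^{-\tau_\Gamma/2}\geq c_2.
\end{equation}

\smallskip\noindent
(2) Let $\Gamma\subset Q$ be compact with $\frac12\leq|\Gamma|<1-\delta_1$. Consider the maximal dyadic subcubes of $Q$ in which $\Gamma$ has density at least $1-\delta_1$. They cover $\Gamma$ up to a null set, and $\Gamma$ has density less than $1-\delta_1$ in each of their parents. The maximal parents have disjoint interiors. So the union of all the parents has measure at least $|\Gamma|/(1-\delta_1)$. Choose a finite union $\Gamma'\subset Q$ of parents with $|\Gamma'|\geq(1+\delta_1)|\Gamma|$.

The parent of a dyadic cube $Q'$ lies in $3Q'$. Conditioning at time $\tau_{\Gamma'}$ and using \eqref{Hit1}, we obtain
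$$
\mE\e^{-\tau_\Gamma/2}\geq c_2\,\mE\e^{-\tau_{\Gamma'}/2}.
$$
After a number of such enlargements bounded in terms of $\delta_1$, we reach a set to which \eqref{Hit1} applies with $Q'=Q$. Thus $\mE\e^{-\tau_\Gamma/2}\geq c_3>0$ for all $\Gamma$ as in the statement. Finally, $\mP(\tau_\Gamma\leq t_0)\geq c_3-\e^{-t_0/2}\geq c_3/2$ for large $t_0$.
\end{proof}

\begin{lemma}\label{LeHol}
Suppose that $\sM_x(\sL)\neq\emptyset$ for all $x$. There are $\gamma>0$ and $C$ such that, for all real $u\in C_b^\infty$,
$$
|u(x)-u(y)|\leq C|x-y|^\gamma\big(\|u\|_\infty+\|\sL u\|_\infty\big).
$$
\end{lemma}

\begin{proof}
Let $\omega(r)$ be the supremum of the oscillations of $u$ over all cubes of side $r$. Fix a cube $Q$ of side $r\leq1$ and a median $m$ of $u$ on $Q$. Put
$$\Gamma=Q\cap\{u\leq m\},\qquad \tau=\tau_\Gamma\wedge t_0r^\alpha.$$
Let $x\in Q$, $\mP\in\sM_x(\sL)$, $R\geq3$ and $\beta_1=\beta\wedge1$. By \eqref{ell} and \eqref{Exit}, $\mP(X_\tau\notin R^kQ)\leq C_1R^{-k\beta_1}$ for $k\geq1$, with $C_1$ independent of $R$. Optional stopping and Lemma \ref{LeHit} give
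$$
u(x)-m\leq(1-\delta_0)\sup_{RQ}(u-m)+C_1\sum_{k\geq1}R^{-k\beta_1}\sup_{R^{k+1}Q}(u-m)+t_0r^\alpha\|\sL u\|_\infty.
$$
Adding the corresponding inequality for $m-u$, we get, for $r\leq1$,
$$
\omega(r)\leq(1-\delta_0)\omega(Rr)+C_1\sum_{k\geq1}R^{-k\beta_1}\omega(R^{k+1}r)+2t_0r^\alpha\|\sL u\|_\infty.
$$
Choose first $R$ large, and then $\gamma\in(0,\beta_1)$ small, so that
$$\vartheta:=(1-\delta_0)R^\gamma+C_1\sum_{k\geq1}R^{(k+1)\gamma-k\beta_1}<1.$$
For $\delta>0$, the number $N_\delta:=\sup_{r\geq\delta}r^{-\gamma}\omega(r)$ is finite and satisfies
$$N_\delta\leq\max\big\{2\|u\|_\infty,\ \vartheta N_\delta+2t_0\|\sL u\|_\infty\big\}.$$
This bounds $N_\delta$ independently of $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{Main1}}
We first suppose that $a\equiv1$. Then the operators $\sL^m$ satisfy all our assumptions with the same $K$. By Lemma \ref{LeLim}(iii), $\sM_x(\sL^m)\neq\emptyset$ for all $x$.

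\smallskip\noindent
(1) \emph{Existence.} Take $\mP_m\in\sM_x(\sL^m)$. Along a subsequence, $\mP_m\to\mP$ weakly. Estimate \eqref{Kry} holds for $\mP_m$, uniformly in $m$. It passes to $\mP$ for $f\in C_c$, and hence for all Borel $f$.

Let $f\in C_c^\infty$. The functions $\sL^mf$ and $\sL f$ are bounded by a constant $C_f$, and $\sL^mf\to\sL f$ in $L^2$ by \eqref{Ser}. For $g\in C_c$ with $|g|\leq C_f$ and $0<s<T$, we therefore have
$$
\limsup_m\mE_m\int_0^T|\sL^mf-g|(X_t)\dif t\leq2C_fs+C_{s,T}\|\sL f-g\|_2.
$$
The same bound holds for $\mE\int_0^T|\sL f-g|(X_t)\dif t$. Choosing first $s$ and then $g$, we see from Lemma \ref{LeLim}(ii) that $\mP\in\sM_x(\sL)$.

\smallskip\noindent
(2) \emph{Uniqueness.} Let $f\in C_c^\infty$ be real, let $\lambda\geq2K^2$, and let $u_m\in H^\infty$ be as in Theorem \ref{ThL2}. These functions are real because $\sL^m$ is a real operator. Under any element of $\sM_x(\sL^m)$ we have $u_m(x)=\mE\int_0^\infty\e^{-\lambda t}f(X_t)\dif t$. Hence
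$$\lambda\|u_m\|_\infty\leq\|f\|_\infty,\qquad \|\sL^mu_m\|_\infty\leq2\|f\|_\infty.$$
By Lemma \ref{LeHol}, the $u_m$ are equicontinuous. They also converge in $H^{\alpha,2}$. So they converge boundedly and pointwise to a continuous function $u$, and $(\lambda-\sL)u_m\to f$ in $L^2$.

Now let $\mP\in\sM(\sL)$ be arbitrary. For $0<s<T$,
$$
\e^{-\lambda s}\mE u_m(X_s)-\e^{-\lambda T}\mE u_m(X_T)=\mE\int_s^T\e^{-\lambda t}(\lambda-\sL)u_m(X_t)\dif t.
$$
Since $s>0$, estimate \eqref{Kry} allows us to let $m\to\infty$. Since $u$ is bounded and continuous, we may then let $s\to0$ and $T\to\infty$. The result is
$$
\mE u(X_0)=\int_0^\infty\e^{-\lambda t}\mE f(X_t)\dif t.
$$
The function $u$ does not depend on $\mP$. By uniqueness of the Laplace transform and right continuity, the law of $X_0$ determines that of each $X_t$. Remark \ref{Std}(d) gives uniqueness.

\smallskip
For general $a$, the operator $a^{-1}\sL$ satisfies the assumptions with $K^2$ in place of $K$ and $1$ in place of $a$. So existence and uniqueness follow from Remark \ref{Std}(c). The strong Markov property then follows from Remark \ref{Std}(b) and (d). \qed

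\medskip
Combining Theorem \ref{Main1}, Corollary \ref{CorC} and Remark \ref{Std}(e), we obtain the following.

\begin{corollary}\label{CorSDE}
Let $L$ be a non-degenerate symmetric $\alpha$-stable process, let $\sigma$ be elliptic, and let $x\in\mR^d$.
\begin{enumerate}[(i)]
\item Let $d\leq2$. Let $\bar L$ be a symmetric $\beta$-stable process independent of $L$, with $\beta<\alpha$, and let $\bar\sigma,b$ be bounded and Borel. Then SDE \eqref{SDE0} has a unique weak solution.
\item If $\sigma$ takes at most two values, then SDE \eqref{SDE} has a unique weak solution in every dimension.
\end{enumerate}
\end{corollary}

\section{Non-uniqueness for SDEs in dimension $d\geq3$}

In this section $d\geq3$, and $L$ is any non-degenerate symmetric $\alpha$-stable process, with exponent $\psi$. Fix $\eps:=1/100$. For $j=1,2,3$, let $\sigma_j$ be the diagonal matrix whose $j$th diagonal entry is $1$ and whose other diagonal entries are $\eps^{1/\alpha}$. Functions on $\mT^d=\mR^d/(2\pi\mZ)^d$ are identified with periodic functions. Integrals over tori are taken with respect to normalized Lebesgue measure.

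\begin{theorem}\label{Main2}
There is a periodic Borel map $\sigma:\mR^d\to\{\sigma_1,\sigma_2,\sigma_3\}$ with the following properties.
\begin{enumerate}[(i)]
\item The equation $\dif X_t=\sigma(X_{t-})\dif L_t$, with $X_0$ uniformly distributed on $[0,2\pi]^d$, has two weak solutions with different laws. Each of them a.s.\ spends zero time in any given Lebesgue null set.
\item Uniqueness in law fails for \eqref{SDE} for all $x$ in a set of positive Lebesgue measure.
\end{enumerate}
\end{theorem}

Let $\cL_j$ be the generator of $\sigma_jL$, and let $\psi_j(\xi)=\psi(\sigma_j\xi)$ be its exponent. For the coordinate vectors $e_1,e_2,e_3$ we have
\begin{equation}\label{G}
\psi_j(e_i)=G_{ij}\psi(e_i),\qquad G_{ii}=1,\quad G_{ij}=\eps\ \ (i\neq j).
\end{equation}
We look for two non-negative solutions $v^\pm=v\pm w:\mT^d\to\mR^3$ of the adjoint resolvent equation $\sum_j(1-\cL_j)v_j^\pm=1$. Equivalently,
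\begin{equation}\label{Adj}
\sum_{j=1}^3(1-\cL_j)v_j=1,\qquad\sum_{j=1}^3(1-\cL_j)w_j=0.
\end{equation}
At almost every point, at most one $v_j$ should be non-zero; there we shall put $\sigma=\sigma_j$. Thus we want the \emph{defect}
$$
\cD(V):=v_1+v_2+v_3-\max_jv_j,\qquad V=(v,w)\in\mR^3\times\mR^3,
$$
to vanish. We shall reduce it step by step, by adding rapid oscillations.

\subsection{Splitting of states}
A \emph{state} is a pair $V=(v,w)\in(0,\infty)^3\times\mR^3$. Let $O$ be the open convex cone of states with $|w_j|<v_j$ for all $j$. Write $G_i=(G_{i1},G_{i2},G_{i3})$ and $\one=(1,1,1)$. For $i=1,2,3$, put
$$
\Lambda_i:=\{(v,w)\in\mR^3\times\mR^3:G_i\cdot v=G_i\cdot w=0\},\qquad\tau_i(V):=\frac{G_i\cdot w}{G_i\cdot v}.
$$
A segment $[V',V'']$ is \emph{admissible} if $V'-V''\in\Lambda_i$ for some $i$.

Let $\kappa=\frac{1-\eps}{1+2\eps}$. The vectors
$$\zeta_1=(1,0,-1)+\kappa\one,\qquad \zeta_2=(0,1,-1)+\kappa\one$$
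form a basis of $G_3^\perp$. So every state $V$ determines numbers $s_1,s_2$ through
\begin{equation}\label{s12}
w-\tau_3(V)v=m(s_1\zeta_1+s_2\zeta_2),\qquad m:=\tfrac13\min_jv_j.
\end{equation}
These numbers are continuous in $V$ and homogeneous of degree zero. Define
$$
U_0:=\big\{V\in O:|\tau_3(V)|+27\max(|s_1|,|s_2|)<1\big\}.
$$
Let $U_{n+1}$ be the union of all admissible segments, including trivial ones, with endpoints in $U_n$. Put $U:=\bigcup_nU_n$. Translates and dilates of admissible segments are admissible. Hence $U$ is an open cone contained in $O$. It contains every admissible segment whose endpoints it contains.

For $F:U\to[0,\infty)$, define
$$
\cR F(V):=\inf\big\{\lambda F(V')+(1-\lambda)F(V'')\big\}\leq F(V).
$$
The infimum is over all admissible segments $[V',V'']\subset U$ and all $\lambda\in(0,1)$ such that $V=\lambda V'+(1-\lambda)V''$. If $F$ also depends on $x\in\mT^d$, then $\cR$ acts with $x$ fixed.

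\begin{lemma}\label{LeAlg}
For every $V\in U$, $\cR^k\cD(V)\downarrow0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $g=\lim_k\cR^k\cD$. Then $0\leq g\leq\cD$, and $g$ is homogeneous of degree one and convex along admissible segments. So it suffices to show that $g=0$ on $U_0$. We do this in three steps.

\smallskip\noindent
(1) Suppose that $V=V'+V''$, where $V',V''$ are states with $\tau_i(V')=\tau_i(V'')$ for some $i$. We then say that $V$ \emph{splits} into $V'$ and $V''$. We use the same word for the outcome of finitely many successive splittings. With $\lambda=G_i\cdot v'/G_i\cdot v$, the segment $[V'/\lambda,V''/(1-\lambda)]$ is admissible and contains $V$. Therefore, by induction,
\begin{equation}\label{Sub}
V\mbox{ splits into }V^1,\dots,V^N\in U\quad\Longrightarrow\quad V\in U,\ \ g(V)\leq\sum_kg(V^k).
\end{equation}
Splittings are preserved by permutations of the three indices. They are also preserved by the maps
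\begin{equation}\label{Sym}
(v,w)\mapsto t(v,cv+sw),\qquad t>0,\ c,s\in\mR.
\end{equation}

A state $(v,cv)$ is called \emph{flat}, with \emph{centre} $c$. If $|c|<1$, it lies in $U_0$. It splits into three flat states with the same centre which are arbitrarily close to $(v_je_j,cv_je_j)$, $j=1,2,3$. So $g$ vanishes on flat states with $|c|<1$.

A state $m(\one,c\one+se)$, where $s\geq0$ and $e$ is a permutation of $(1,0,-1)$, is called \emph{standard}, with \emph{mass} $m$, \emph{centre} $c$ and \emph{amplitude} $s$.

\smallskip\noindent
(2) We claim that there is $\Theta>13/12$ with the following property. Every standard state with parameters $(m,c,s)$ splits into three flat states and two standard states of mass $m/6$ and amplitude $s/\Theta$. All five centres lie within $2s$ of $c$.

Let $S=(\one,(1,0,-1))$ and $y=(3,\eps,\eps)$. Since $\tau_1(S)=\kappa$, the state
$$
(v,w):=S+(y,\kappa y)=\big((4,1+\eps,1+\eps),\ (1+3\kappa,\eps\kappa,\eps\kappa-1)\big)
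$$
splits into $S$ and a flat state. Put $\kappa'=-\tau_3(v,w)$ and $z=w+\kappa'v$. Direct computation gives
$$0.97<\kappa<1,\qquad 0.89<\kappa'<0.9.$$
Consider the three states
$$
P=(v,z),\quad P^*=\big((v_2,v_1,v_3),-(z_2,z_1,z_3)\big),\quad P^0=\big((1-\eps,1-\eps,4-2\eps),0\big).
$$
All of them have $\tau_3=0$, so their sum splits into them. This sum is
$$
6\big(\one,\Theta(1,-1,0)\big),\qquad6\Theta:=z_1-z_2=1+(3-\eps)(\kappa+\kappa')>6.5.
$$
By \eqref{Sym}, $P$ splits into a standard state with parameters $(1,\kappa',1)$ and a flat state with centre $\kappa+\kappa'$. The same is true of $P^*$, with the opposite centres. This proves the claim for one standard state with parameters $(6,0,\Theta)$. The general case follows from \eqref{Sym} and a permutation.

\smallskip\noindent
(3) Let $V=(v,w)\in U_0$. In the notation of \eqref{s12}, put
$$\tau=\tau_3(V),\qquad s=\max(|s_1|,|s_2|),\qquad r=|\tau|+27s<1.$$
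Then $V$ is the sum of the three states
$$\big(v-2m\one,\ \tau(v-2m\one)\big),\qquad m(\one,\tau\one+s_k\zeta_k),\quad k=1,2.$$
All three have $\tau_3=\tau$, so $V$ splits into them. The first is flat. The other two are standard, with centres $\tau+\kappa s_k$ and amplitudes $|s_k|$.

Apply step (2) to all the standard states, $n$ times in succession. Along each branch, the centre moves by at most $2s\sum_{k\geq0}\Theta^{-k}\leq26s$. Thus $V$ splits into flat states and $2^{n+1}$ standard states of mass $6^{-n}m$ and amplitude at most $\Theta^{-n}$. All centres lie in $[-r,r]$. The open cone $U_0$ contains the compact set $\{(\one,c\one):|c|\leq r\}$. So, for large $n$, all these states belong to $U_0$. The defect of a standard state is twice its mass. Hence \eqref{Sub} gives $g(V)\leq4m\,3^{-n}$, and we let $n\to\infty$.
\end{proof}

\subsection{Solutions of the adjoint equation}
A \emph{relaxed solution} is a map $V=(v,w)\in C^\infty(\mT^d;U)$ satisfying \eqref{Adj}. For a relaxed solution, both $\sum_jv_j^+$ and $\sum_jv_j^-$ are probability densities, as we see by integrating \eqref{Adj}. We shall keep them apart by means of the functional
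$$
\cJ(V):=\int_{\mT^d}(w_1+w_2+w_3)\cos x_1\,\dif x.
$$

\begin{lemma}\label{LeOsc}
Let $F:\mT^d\times U\to[0,\infty)$ be upper semicontinuous. Then so is $\cR F$. For every relaxed solution $V$, every $k\geq1$ and every $\delta>0$, there is a relaxed solution $\tilde V$ such that
$$
\int F(x,\tilde V(x))\dif x\leq\int\cR^kF(x,V(x))\dif x+\delta,\qquad|\cJ(\tilde V)-\cJ(V)|\leq\delta.
$$
\end{lemma}

\begin{proof}
A small translate of an admissible segment in $U$ is again such a segment. This gives the upper semicontinuity of $\cR F$. By induction, it remains to treat $k=1$.

\smallskip\noindent
(1) We first construct the oscillations. The function $x\mapsto\cR F(x,V(x))$ is bounded and upper semicontinuous. So there is a continuous function $\Gamma$ with
$$\Gamma>\cR F(\cdot,V),\qquad \int\Gamma\leq\int\cR F(\cdot,V)+\delta/3.$$
For $y\in\mT^d$, choose $V',V'',\lambda$ as in the definition of $\cR F(y,V(y))$, giving a value less than $\Gamma(y)$. Put $Z=V'-V''$, which lies in some $\Lambda_i$. Consider the step function on $\mT^1$ equal to $1-\lambda$ on an arc of measure $\lambda$, and to $-\lambda$ elsewhere. Mollifying it, we get $h\in C^\infty(\mT^1;[-\lambda,1-\lambda])$ with mean zero such that
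\begin{equation}\label{Loc}
V(x)+[-\lambda,1-\lambda]Z\subset U,\qquad\int_{\mT^1}F(x,V(x)+h(s)Z)\dif s<\Gamma(x)
\end{equation}
at $x=y$. By upper semicontinuity and Fatou's lemma, \eqref{Loc} holds for all $x$ in a closed ball around $y$.

Cover $\mT^d$ by the interiors of finitely many such balls $B_l$, with data $h_l,Z^l,i_l$. The open sets $Q_l=\operatorname{int}B_l\setminus\bigcup_{l'<l}B_{l'}$ are disjoint, and their union has full measure. Let $\cK\subset U$ be a compact neighbourhood of the union of all the segments in \eqref{Loc}, over all $l$ and all $x\in B_l$. Since $F$ is bounded on $\mT^d\times\cK$, we can choose $\chi_l\in C_c^\infty(Q_l;[0,1])$, equal to $1$ on most of $Q_l$, such that
\begin{equation}\label{Av}
\sum_l\int_{Q_l}\int_{\mT^1}F\big(x,V(x)+\chi_l(x)h_l(s)Z^l\big)\dif s\dif x\leq\int\Gamma+\delta/3.
\end{equation}
For a positive integer $N$, put
$$W^N(x):=\sum_l\chi_l(x)h_l(Nx_{i_l})Z^l.$$

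\smallskip\noindent
(2) We now restore equation \eqref{Adj}. For $W=(v,w)$, write $W_j=(v_j,w_j)\in\mR^2$. Define
$$
M_j:=\frac{1+\psi_j}{3+\psi_1+\psi_2+\psi_3},\qquad Y^N:=\sum_jM_j(\mathrm D)W_j^N,\qquad V^N_j:=V_j+W_j^N-Y^N.
$$
The $M_j$ are bounded, real and even, so $V^N$ is smooth and real. By construction, $\sum_j(1-\cL_j)(W_j^N-Y^N)=0$. Thus $V^N$ satisfies \eqref{Adj}. Expanding $\chi_l$ and $h_l$ in Fourier series, we find
$$
\|Y^N\|_\infty\leq\sum_l\sum_{\xi\in\mZ^d}\sum_{n\neq0}|\hat\chi_l(\xi)||\hat h_l(n)|\,\Big|\sum_jM_j(\xi+nNe_{i_l})Z_j^l\Big|.
$$
The $\psi_j$ are continuous, even and homogeneous. So \eqref{G} implies that
$$M_j(\xi+nNe_i)\to\frac{G_{ij}}{1+2\eps}\quad\mbox{as }N\to\infty,\ n\neq0.$$
Since $Z^l\in\Lambda_{i_l}$, dominated convergence gives $\|Y^N\|_\infty\to0$. For large $N$, therefore, $V^N$ takes values in $\cK$ and is a relaxed solution.

Since $W^N\to0$ weakly, $\cJ(V^N)\to\cJ(V)$. If $F$ is continuous, periodic averaging shows that $\int F(x,V^N)\dif x$ tends to the left side of \eqref{Av}. In general, $F$ is a decreasing limit of continuous functions on $\mT^d\times\cK$. So $\limsup_N\int F(x,V^N)\dif x$ is at most the left side of \eqref{Av}. We take $\tilde V=V^N$ with $N$ large.
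\end{proof}

The next lemma says that a small defect can be removed at a small cost in $L^1$. The auxiliary function in its proof is modelled on those used by Burkholder \cite{Bu} for weak type inequalities.

\begin{lemma}\label{LeStep}
There is an absolute constant $C$ with the following property. For every relaxed solution $V$ and every $\delta\in(0,1)$, there is a relaxed solution $\tilde V$ such that
$$
\int\cD(\tilde V)\leq\delta,\qquad|\cJ(\tilde V)-\cJ(V)|\leq\delta,\qquad\|\tilde V-V\|_1^2\leq C\Big(\int\cD(V)+\delta\Big).
$$
\end{lemma}

\begin{proof}
For $y,z\in(0,\infty)^3$ and $l\in\{1,2,3\}$, put $|y|_1=y_1+y_2+y_3$ and
$$
\Psi_l(y,z):=\min\Big\{y_l^2,\ (z_l-y_l)^2+\sum_{j\neq l}\big[y_l^2-(y_l-200z_j)_+^2\big]\Big\}.
$$
The terms in square brackets are non-negative. We have
\begin{equation}\label{Bel}
\Psi_l(y,z)\geq(y_l-z_l)_+^2,\qquad\Psi_l(y,y)\leq400\,y_l\sum_{j\neq l}y_j.
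\end{equation}

We claim that $\Psi_l(y,\cdot)$ is concave in every direction $e$ with $G_i\cdot e=0$. Such a direction satisfies $e_l^2\leq2\eps^{-2}\sum_{j\neq l}e_j^2$. On the open set where $\Psi_l<y_l^2$, we have $200z_j<y_l$ for $j\neq l$. There the second derivative in the direction $e$ equals
$$2e_l^2-2\cdot200^2\sum_{j\neq l}e_j^2\leq0.$$
At every other point, $\Psi_l(y,\cdot)$ attains its maximum. So the midpoint concavity inequality holds for small increments around each point. Since $\Psi_l$ is continuous, the claim follows.

Write $V(x)=(v(x),w(x))$. For a state $V'=(v',w')\in U$, define
$$
\Psi(x,V'):=\sum_\pm\frac1{|v^\pm(x)|_1}\sum_{l=1}^3\Psi_l\big(v^\pm(x),v'\pm w'\big).
$$
This function is continuous, and concave in $V'$ along admissible segments. For each $l_0$ we have $\sum_l\sum_{j\neq l}y_ly_j\leq2|y|_1\sum_{j\neq l_0}y_j$. So \eqref{Bel} gives $\Psi(x,V(x))\leq C_0\cD(V(x))$, with an absolute constant $C_0$.

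Let $M=(C_0+1)/\delta$ and $F=M\cD+\Psi$. By concavity and induction, $\cR^kF\leq M\cR^k\cD+\Psi$. By Lemma \ref{LeAlg} and dominated convergence, $M\int\cR^k\cD(V)\leq\delta/2$ for large $k$. Lemma \ref{LeOsc} now provides a relaxed solution $\tilde V$ with $|\cJ(\tilde V)-\cJ(V)|\leq\delta$ and
$$
M\int\cD(\tilde V)+\int\Psi(x,\tilde V)\leq C_0\int\cD(V)+\delta.
$$
Since $\int\cD(V)\leq1$, we get $\int\cD(\tilde V)\leq\delta$. Finally, $\int|\tilde v^\pm|_1=\int|v^\pm|_1=1$. So, by \eqref{Bel} and the Cauchy--Schwarz inequality,
$$
\sum_l\int|\tilde v_l^\pm-v_l^\pm|=2\sum_l\int(v_l^\pm-\tilde v_l^\pm)_+\leq2\sqrt3\Big(\int\Psi(x,\tilde V)\Big)^{1/2}.
$$
This proves the last estimate.
\end{proof}

\subsection{Proof of Theorem \ref{Main2}}
There are two steps.

\smallskip\noindent
(1) \emph{The coefficient.} For small $\delta>0$, the pair
$$
v=\tfrac13\one,\qquad w=\delta\cos x_1\,\big(1+\psi_2(e_1),\,-1-\psi_1(e_1),\,0\big)
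$$
is a relaxed solution $V^0$ with values in $U_0$. We have $\cJ(V^0)\neq0$, because $\psi_1(e_1)\neq\psi_2(e_1)$. Applying Lemma \ref{LeStep} repeatedly, we obtain relaxed solutions $V^n$ with
\begin{gather*}
\int\cD(V^n)\leq4^{-n},\qquad\|V^{n+1}-V^n\|_1\leq C2^{-n},\\
|\cJ(V^{n+1})-\cJ(V^n)|\leq2^{-n-2}|\cJ(V^0)|.
\end{gather*}
They converge in $L^1$ to some $V=(v,w)$. This limit satisfies $\cJ(V)\neq0$, and $|w_j|\leq v_j$ and $\cD(V)=0$ almost everywhere. So there is a Borel partition $E_1,E_2,E_3$ of $\mT^d$ such that $v_j=0$ a.e.\ outside $E_j$. Put
$$
\sigma:=\sum_j1_{E_j}\sigma_j,\qquad\sL:=\sum_j1_{E_j}\cL_j,\qquad\rho^\pm:=\sum_jv_j^\pm.
$$
Then $v_j^\pm=1_{E_j}\rho^\pm$ a.e. The probability densities $\rho^+$ and $\rho^-$ are different, since $\cJ(V)\neq0$.

\smallskip\noindent
(2) \emph{The two processes.} Fix a sign, and write
$$\rho=\rho^\pm,\qquad \rho_n=\sum_jv_j^{n,\pm},\qquad a_j^n=v_j^{n,\pm}/\rho_n.$$
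For $r>0$, let $\cL_j^r=(\e^{r\cL_j}-I)/r$. This operator is symmetric on $L^2(\mT^d)$. For $f\in C_b^\infty$, we have $\|\cL_j^rf\|_\infty\leq\|\cL_jf\|_\infty$, and $\cL_j^rf\to\cL_jf$ uniformly as $r\to0$. Choose $r_n\to0$ such that
$$\sum_j\|(\cL_j^{r_n}-\cL_j)v_j^{n,\pm}\|_1\leq1/n.$$
The operator $\cG_n:=\sum_ja_j^n\cL_j^{r_n}$ generates a Markov process on $\mR^d$ jumping at rate $1/r_n$. Let $\mP_n$ be its law when $X_0$ is uniform on $[0,2\pi]^d$.

Let $\varphi$ be bounded, Borel and periodic, and put $u=(1-\cG_n)^{-1}\varphi$. Then $u$ is periodic, $\sup|u|\leq\sup|\varphi|$, and
$$
\int\varphi\rho_n=\sum_j\int u\,(1-\cL_j^{r_n})v_j^{n,\pm},\qquad\int u=\mE_n\int_0^\infty\e^{-t}\varphi(X_t)\dif t.
$$
By \eqref{Adj} and the choice of $r_n$, it follows that
\begin{equation}\label{Occ}
\Big|\mE_n\int_0^\infty\e^{-t}\varphi(X_t)\dif t-\int\varphi\rho_n\Big|\leq\frac{\sup|\varphi|}n.
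\end{equation}
By Lemma \ref{LeLim}(i), $\mP_n$ converges along a subsequence to some $\mP^\pm$. From \eqref{Occ} we get
\begin{equation}\label{Occ2}
\mE^\pm\int_0^\infty\e^{-t}\varphi(X_t)\dif t=\int\varphi\rho^\pm,
\end{equation}
first for continuous periodic $\varphi$, and then for all bounded Borel periodic $\varphi$.

We now verify the hypothesis of Lemma \ref{LeLim}(ii). Given $f\in C_c^\infty$, take $g=\sum_j\phi_j\cL_jf$, where the $\phi_j$ are continuous and periodic. Then
$$|\cG_nf-g|\leq C_f\sum_j|a_j^n-\phi_j|+o(1)$$
uniformly on $\mR^d$. Moreover,
$$\int|a_j^n-\phi_j|\rho_n=\int|v_j^{n,\pm}-\phi_j\rho_n|\to\int|1_{E_j}-\phi_j|\rho.$$
By \eqref{Occ} and \eqref{Occ2}, both terms in Lemma \ref{LeLim}(ii) are at most
$$C_f\e^T\sum_j\int|1_{E_j}-\phi_j|\rho.$$
This can be made arbitrarily small by the choice of the $\phi_j$. Hence $\mP^\pm\in\sM(\sL)$.

By Remark \ref{Std}(e), $\mP^+$ and $\mP^-$ are laws of weak solutions with the same initial law. By \eqref{Occ2}, they are different, and neither spends time in a given null set. This proves (i). Their conditional laws given $X_0=x$ belong to $\sM_x(\sL)$ for almost every $x\in[0,2\pi]^d$. These conditional laws cannot agree for almost every $x$, which proves (ii). \qed

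\end{document}
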